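\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{Binding of Homonuclear Molecules in Hartree--Fock Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the geometry optimization problem for neutral molecules in Hartree--Fock theory. An optimal geometry is known to exist in the Schr\"odinger and Thomas--Fermi--von Weizs\"acker theories, while in Hartree--Fock theory closed-shell atoms are commonly believed to repel each other. We prove that every neutral homonuclear diatomic molecule has an optimal Hartree--Fock geometry, whatever the nuclear charge and the number of spin states. The reason is that, at large distance, exchange exceeds Pauli repulsion by a logarithmic factor. We also show that a general neutral molecule can only dissociate into neutral fragments with no multipole moments and with pairwise distinct decay rates.
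\end{abstract}

\section{Introduction}

This paper concerns the following variational problem of Hartree--Fock (HF) theory. Fix the number $q\ge1$ of spin states, a list $z=(z_1,\dots,z_M)$ of positive integer charges with sum $|z|$, and distinct nuclear positions $X=(X_1,\dots,X_M)$ in $\R^3$. Set
\begin{equation}\label{1.1}
E(N;z,X):=\inf\Big\{\cE_X\Big(\sum_{i=1}^N|u_i\rangle\langle u_i|\Big):\ u_i\in H^1(\R^3;\C^q),\ \langle u_i,u_j\rangle=\delta_{ij}\Big\},
\end{equation}
where, for a self-adjoint operator $\gamma$ of finite rank with density $\rho_\gamma$,
\[
\cE_X(\gamma):=\Tr(-\Delta-V_X)\gamma+\frac12D(\rho_\gamma,\rho_\gamma)-\frac12\cK(\gamma,\gamma)+\sum_{m<n}\frac{z_mz_n}{|X_m-X_n|}.
\]
Here $V_X(x)=\sum_mz_m|x-X_m|^{-1}$, and the direct and exchange forms are
\[
D(f,h)=\iint\frac{\overline{f(x)}h(y)}{|x-y|}\,dxdy,\qquad
\cK(\gamma,\gamma')=\iint\frac{\operatorname{tr}_{\C^q}\gamma(x,y)\gamma'(y,x)}{|x-y|}\,dxdy.
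\]
The geometry optimization problem for the neutral molecule $z$ is
\begin{equation}\label{1.2}
I(z):=E(|z|;z),\qquad\text{where}\quad E(N;z):=\inf_XE(N;z,X).
\end{equation}
We call $z$ \emph{stable} if the infimum $I(z)$ is attained at some $X$.

For fixed nuclei we use the following classical facts \cite{LS,Lions}, whose proofs do not depend on $q$. If $1\le N\le|z|$, then \eqref{1.1} has a minimizer $P=\sum_i|u_i\rangle\langle u_i|$, and
\begin{equation}\label{1.3}
E(N;z,X)<E(N-1;z,X).
\end{equation}
After a unitary change of basis, the orbitals solve the HF system
\begin{equation}\label{1.4}
(-\Delta-\Phi-K_P)u_i=-\kappa_i^2u_i,\qquad\kappa_i>0,
\end{equation}
where $\Phi=V_X-\rho_P*|\cdot|^{-1}$ and $K_Pv=\sum_k\big((u_k^*v)*|\cdot|^{-1}\big)u_k$, and $u_k^*v$ is the pointwise product in $\C^q$. The orbitals belong to $H^2$, are smooth away from the nuclei, and satisfy
\begin{equation}\label{1.5}
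|u_i(x)|\le Ce^{-c|x|}.
\end{equation}
A minimizer with $N=|z|$ is called a \emph{ground state} of $(z,X)$.

The analogue of \eqref{1.2} is understood in several other models. No molecule binds in Thomas--Fermi theory \cite{Teller}. In the Schr\"odinger theory, Lieb and Thirring \cite{LT} proved that neutral fragments always attract through van der Waals forces. Catto and Lions \cite{CL} proved binding of neutral systems in the Thomas--Fermi--von Weizs\"acker and Hartree models. In HF theory there is no van der Waals force, and orthonormality produces a repulsion. The existence of an optimal geometry was therefore left open; see the survey \cite{LBL}. We know of no earlier proof for general nuclear charge, even with two equal nuclei. For helium, the computed HF curves are repulsive, which suggests a negative answer.

The same competition occurs for the fermionic Schr\"odinger system with local energy $-\frac1p\int\rho^p$. Gontier, Lewin and Nazar \cite{GLN} proved that two copies of a ground state attract if $p<2$, because the nonlinear interaction then decays more slowly than the cost of orthogonalization. At the quartic exponent $p=2$ the two rates agree, and on the line there is no binding \cite{FGL}. Chen, Guo, Luo and Wei \cite{CGLW} resolved this threshold for two particles on the line. They decomposed the state into two bumps, observed that the overlap is spread along the whole segment between them, and compared the \emph{prefactors} of the exponentially small terms. The HF energy is quartic, so it lies exactly at this threshold. The purpose of the present paper is to carry out the comparison of prefactors for \eqref{1.2}. The outcome is binding.

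\begin{thm}\label{thm}
Let $Z\ge1$ and $q\ge1$ be integers. Then the molecule $(Z,Z)$ is stable, and $I(Z,Z)<2I(Z)$. Moreover, there are $c>0$ and an occupied orbital energy $-\kappa^2$ of the atom such that
\begin{equation}\label{1.6}
E(2Z;(Z,Z),X)\le2I(Z)-c\,R^{\frac2\kappa-1}e^{-2\kappa R}\log R
\end{equation}
whenever $R=|X_1-X_2|$ is sufficiently large.
\end{thm}

In particular, He$_2$, Ne$_2$ and all other noble gas dimers are bound in HF theory. This does not contradict the computations, since \eqref{1.6} only takes effect at large distances, where the gain is extremely small.

The logarithm in \eqref{1.6} is classical for two hydrogen atoms. It appears in Sugiura's formula \cite{Sug} for the exchange integral, and Herring \cite{Her} pointed out that it gives the Heitler--London singlet--triplet splitting the wrong sign at large distances. Since the Heitler--London triplet is a Slater determinant, the case $Z=q=1$ of \eqref{1.6} can be read off from their formulas. For a general atom the orbitals are not explicit, and they are not known to be radial, positive or unique. We deal with this in three steps.

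In the first step we prove that the orbitals $u=(u_1,\dots,u_N)$ of any ground state satisfy
\begin{equation}\label{1.7}
r^{1-\frac1{2\kappa}}e^{\kappa r}u(r\,\cdot)\to f\neq0\quad\text{in }L^2(S^2)\quad\text{as }r\to\infty
\end{equation}
for some $\kappa\in\{\kappa_1,\dots,\kappa_N\}$. We call $\kappa$ the \emph{decay rate} of the ground state. The long-range form of atomic orbitals was discussed in \cite{HMS}. What we need is a proof that $f\ne0$, without symmetry, in the presence of coupled channels. It is based on a frequency function in the spirit of \cite{AN,FS}.

In the second step we place two ground states at distance $R$ and average over their orientations, as in \cite{LT}. The overlap has size $\Sigma_R=R^{1/\kappa}e^{-\kappa R}$, and orthogonalization costs at most $C\Sigma_R^2/R$. By \eqref{1.7}, the overlap density is coherent on a tube of length $R$ and width $\sqrt R$. Such a tube has capacity of order $R/\log R$, so the exchange term gains at least $c\Sigma_R^2\log R/R$.

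In the third step we show that a non-compact minimizing sequence of \eqref{1.2} splits into stable neutral fragments. For $(Z,Z)$ this is excluded by the second step.

These steps also apply to general molecules. We call a ground state $P$ of $(z,X)$ \emph{multipole-free} if $\int h\rho_P\,dx=\sum_mz_mh(X_m)$ for all harmonic polynomials $h$. We write $z\cup z'$ for the concatenation of two lists.

\begin{prop}\label{prop}
Let $z$ be any list of positive integers.
\begin{enumerate}
\item[(i)] We have $I(z\cup z)<2I(z)$.
\item[(ii)] If $z$ is not stable, then it has a partition into stable lists $z^1,\dots,z^J$, $J\ge2$, with $I(z)=\sum_jI(z^j)$. For any choice of optimal geometries and ground states of the $z^j$, these states are multipole-free and have pairwise distinct decay rates. In particular, no two fragments consist of the same nuclei.
\item[(iii)] For all $Z,n\ge1$, the cluster of $k$ atoms of charge $Z$ is stable for at least $\log_2(n+1)$ values of $k\in\{1,\dots,n\}$.
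\end{enumerate}
\end{prop}

The counting argument for (iii) is taken from \cite{GLN}. We do not decide whether \emph{every} neutral molecule is stable. By (ii), the only remaining obstruction is a family of multipole-free fragments with distinct decay rates, as is expected for two different noble gas atoms.

Section 2 proves \eqref{1.7}, and Section 3 estimates the energy of two distant fragments. Section 4 analyzes minimizing sequences and ends, in Subsection 4.1, with the proofs of Theorem \ref{thm} and Proposition \ref{prop}. Two auxiliary lemmas are collected in Appendix A.

\section{Limiting Profile of Orbitals as $|x|\to\infty$}

Throughout this section, $u=(u_1,\dots,u_N)$ are the orbitals of a ground state of $(z,X)$, so that $N=|z|$. We denote by $\|\cdot\|$ the norm of $L^2(S^2;\C^{qN})$ for the normalized surface measure.

\begin{prop}\label{P2}
There exist $\kappa\in\{\kappa_1,\dots,\kappa_N\}$ and $f\in L^2(S^2;\C^{qN})\setminus\{0\}$ such that, with
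\begin{equation}\label{2.1}
b:=\frac1{2\kappa},\qquad g(r):=(1+r)^{b-1}e^{-\kappa r},
\end{equation}
we have $\|g(r)^{-1}u(r\,\cdot)-f\|\to0$ as $r\to\infty$. Moreover, $\|u(r\,\cdot)\|\le Cg(r)$ for all $r\ge0$.
\end{prop}

We first reduce \eqref{1.4} to an evolution equation of first order. By \eqref{1.5}, orthonormality and neutrality,
\[
\Phi(x)=O(|x|^{-2}),\qquad(u_k^*u_i)*|\cdot|^{-1}(x)=\delta_{ki}|x|^{-1}+O(|x|^{-2}).
\]
Put $y(r):=r\,u(r\,\cdot)$, and let $y_{i\ell}$ be the projection of its $i$-th orbital on the spherical harmonics of degree $\ell$. For $r\ge r_0$, with $r_0$ large, \eqref{1.4} becomes
\begin{equation}\label{2.2}
y_{i\ell}''=\Big(\kappa_i^2-\frac1r+\frac{\ell(\ell+1)}{r^2}\Big)y_{i\ell}+h_{i\ell},\qquad\|h(r)\|\le Cr^{-2}\|y(r)\|.
\end{equation}
Let $a_{i\ell}$ and $w_{i\ell}=a_{i\ell}-a_{i0}$ be the functions given by Lemma \ref{A1} for $\kappa=\kappa_i$. Let $a(r)$ be the operator that multiplies $y_{i\ell}$ by $a_{i\ell}(r)$.

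\begin{lem}\label{L2}
If $r_0$ is large, then for all $r\ge r_0$,
\begin{equation}\label{2.3}
y'=-ay+\eta,\qquad\|\eta(r)\|\le Cr^{-2}\|y(r)\|.
\end{equation}
\end{lem}

\noindent\textbf{Proof.} By \eqref{2.2}, $(\|y\|^2)''\ge0$ on $[r_0,\infty)$. Since $\|y\|^2$ is integrable, it is nonincreasing. Define $\eta:=y'+ay$. The Riccati equation \eqref{A.1} gives $\eta_{i\ell}'=a_{i\ell}\eta_{i\ell}+h_{i\ell}$. Each $\eta_{i\ell}$ is square integrable, while nonzero solutions of the homogeneous equation grow exponentially. Hence
\[
\eta_{i\ell}(r)=-\int_r^\infty\exp\Big(-\int_r^sa_{i\ell}\Big)h_{i\ell}(s)\,ds.
\]
Since $a_{i\ell}\ge\kappa_i/2$, Minkowski's inequality and the monotonicity of $\|y\|$ give
\[
\|\eta(r)\|\le C\int_r^\infty e^{-c(s-r)}s^{-2}\|y(s)\|\,ds\le Cr^{-2}\|y(r)\|.\qquad\qed
\]

\noindent\textbf{Proof of Proposition \ref{P2}.} Wherever $y\ne0$, put $\hat y=y/\|y\|$. Write $\langle\cdot\rangle$ for the average over $(i,\ell)$ with the weights $\|\hat y_{i\ell}\|^2$, and set
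\[
\cN:=\langle a\rangle>0,\qquad\cV:=\langle(a-\cN)^2\rangle.
\]
The sums below may be differentiated termwise, because $y$ is smooth and $a_{i\ell},a'_{i\ell}$ grow at most polynomially in $\ell$. By \eqref{2.3},
\begin{equation}\label{2.4}
(\log\|y\|)'=-\cN+O(r^{-2}),\qquad\hat y'=-(a-\cN)\hat y+O(r^{-2}).
\end{equation}
Since $\operatorname{Re}(\hat y,\hat y')_{L^2(S^2)}=0$, it follows that
\begin{equation}\label{2.5}
\cN'=\langle a'\rangle+2\operatorname{Re}\big((a-\cN)\hat y,\hat y'\big)_{L^2(S^2)}\le\langle a'\rangle-\cV+Cr^{-4}.
\end{equation}

\emph{Step 1. We show that $y$ does not vanish and that $\cN$ tends to some $\kappa_i$.} If $y(r_0)=0$, then $u=0$ outside a ball, by the monotonicity of $\|y\|$. Away from the nuclei we have $|\Delta u|\le C|u|$ locally, so unique continuation \cite[Section 17.2]{Hor} would give $u\equiv0$. Thus $y(r_0)\ne0$. As long as $y\neq0$, Lemma \ref{A1} and \eqref{2.5} yield
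\begin{equation}\label{2.6}
\cN'\le Cr^{-2}-r^{-1}\langle w\rangle-\cV.
\end{equation}
Hence $\cN$ stays bounded, and by \eqref{2.4}, $y$ never vanishes. Also by \eqref{2.6}, $\cN$ has a limit $\kappa$, and $r^{-1}(\langle w\rangle+\cV)$ is integrable. So $\langle w\rangle+\cV\to0$ along a sequence $r_n\to\infty$. Since
\[
\min_i|a_{i0}-\cN|\le\langle w\rangle+\sqrt{\cV}
\]
and $a_{i0}\to\kappa_i$, we get $\kappa\in\{\kappa_1,\dots,\kappa_N\}$.

\emph{Step 2. We estimate the speed of convergence.} Let $a_*=a_{i0}$ for an index with $\kappa_i=\kappa$, and put $\nu:=\cN-a_*$, so that $\nu\to0$. We claim that for large $r$ and all $(i,\ell)$,
\begin{equation}\label{2.7}
a_{i\ell}'-a_*'\le\frac12(a_{i\ell}-\cN)^2-\frac3{2r}(a_{i\ell}-a_*)_+.
\end{equation}
Fix $\delta>0$ such that $4\delta$ is smaller than every $\kappa_i$ and every nonzero difference $|\kappa_i-\kappa_j|$. Take $r$ so large that $|\nu|\le\delta/2$. There are three cases.
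\begin{itemize}
\item If $|a_{i\ell}-a_*|\ge\delta$, then $|a_{i\ell}-\cN|\ge\frac12|a_{i\ell}-a_*|$. The right side of \eqref{2.7} is at least $\delta^2/16$ for $r\ge24/\delta$, and the left side is at most $Cr^{-2}$.
\item If $|a_{i\ell}-a_*|<\delta$ and $\kappa_i=\kappa$, then $a_{i\ell}-a_*=w_{i\ell}\le\kappa/4$, and \eqref{2.7} follows from \eqref{A.3}.
\item If $|a_{i\ell}-a_*|<\delta$ and $\kappa_i\ne\kappa$, then $|a_{i0}-a_*|\ge3\delta$ for large $r$. Since $w_{i\ell}\ge0$, this forces $w_{i\ell}\ge2\delta$. By \eqref{A.3}, the left side of \eqref{2.7} is at most $Cr^{-2}-2\delta/r\le-3\delta/(2r)$.
\end{itemize}
This proves the claim. Averaging \eqref{2.7} and using \eqref{2.5}, we obtain
\[
\nu'\le-\frac12\cV-\frac3{2r}\nu_++Cr^{-4}.
\]
In particular $(r^{3/2}\nu)'\le Cr^{-5/2}$, so $\nu\le Cr^{-3/2}$. Integrating from $r$ to $\infty$ also gives $\nu(r)\ge\frac12\int_r^\infty\cV-Cr^{-3}$. Therefore
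\begin{equation}\label{2.8}
|\nu(r)|+\int_r^\infty\cV\,ds\le Cr^{-3/2}.
\end{equation}

\emph{Step 3. Conclusion.} By \eqref{2.8} and Cauchy--Schwarz, $\int_r^{2r}\sqrt\cV\,ds\le Cr^{-1/4}$. So $\|\hat y'\|$ is integrable by \eqref{2.4}, and $\hat y$ converges to a unit vector. By \eqref{2.4}, \eqref{2.8} and \eqref{A.2},
\[
(\log\|y\|)'=-\kappa+b/r+O(r^{-3/2}),
\]
so $r^{-b}e^{\kappa r}\|y\|$ has a positive finite limit. This proves the convergence. The upper bound follows because $u$ is bounded.\qed

\section{Refined Energy Estimates as $R\to\infty$}

Consider ground states of two configurations $(z^A,X^A)$ and $(z^B,X^B)$, with energies $E_A,E_B$ and orbitals $u^0_i,v^0_j$. We assume that they have the same decay rate $\kappa$, and we denote their profiles from Proposition \ref{P2} by $f$ and $\tilde f$. Choose $r_*\ge1$ such that all nuclei lie in $B(0,r_*)$, and put $\be=(1,0,0)$.

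\begin{prop}\label{P3}
There is $c>0$ such that, for every large $R$, there are rotations $O,O'$ for which
\[
E\big(|z^A|+|z^B|;\,z^A\cup z^B,\,OX^A\cup(O'X^B+R\be)\big)\le E_A+E_B-cR^{\frac2\kappa-1}e^{-2\kappa R}\log R.
\]
\end{prop}

Let $O,O'\in SO(3)$ and $U\in U(q)$ be independent and Haar distributed. We write $\Ex$ for the expectation and $\|\cdot\|_\Ex$ for the corresponding $L^2$ norm. Define
\[
u_i(x):=u_i^0(O^{-1}x),\qquad v_j(x):=Uv_j^0\big(O'^{-1}(x-R\be)\big),
\]
and move the nuclei accordingly. The projections $P$ and $Q$ on the spans of the $u_i$ and of the $v_j$ are ground states of the moved fragments. Let $\Phi_A,\Phi_B$ be their potentials as in \eqref{1.4}, and let $\mu_A,\mu_B$ be their nuclear charge measures. Our trial state is the projection $\Gamma$ on $\operatorname{Ran}P+\operatorname{Ran}Q$, and $\cE$ denotes the functional with all the nuclei. We use the quantities
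\begin{gather*}
\mathcal C:=D(\mu_A-\rho_P,\mu_B-\rho_Q),\qquad\sigma:=\int|u||v|\,dx,\qquad\Sigma_R:=R^{2b}e^{-\kappa R},\\
\tau:=\int\Big(\frac{|u||v|}{1+|x|}+\frac{|u||v|}{1+|x-R\be|}\Big)dx+\|u\|_{L^2(B(R\be,2r_*))}+\|v\|_{L^2(B(0,2r_*))}.
\end{gather*}
All constants in this section are independent of $R,O,O'$ and $U$.

\begin{lem}\label{L3a}
For large $R$, the projection $\Gamma$ has rank $|z^A|+|z^B|$, and
\[
\cE(\Gamma)\le E_A+E_B+\mathcal C-\cK(P,Q)+C\big(\sigma\tau+\sigma^2/R\big).
\]
\end{lem}

\noindent\textbf{Proof.} By \eqref{1.5},
\begin{equation}\label{3.1}
|u(x)||v(x)|\le Ce^{-cR}e^{-c|x|},\qquad\sigma\le Ce^{-cR}.
\end{equation}
Let $(\xi_\alpha)$ be the combined family $(u_i,v_j)$. Its Gram matrix is $G=1+S$, where $S$ has zero diagonal blocks and entries bounded by $\sigma$. So $G$ is invertible for large $R$, and $\Gamma=\sum(G^{-1})_{\alpha\beta}|\xi_\alpha\rangle\langle\xi_\beta|$. Since $G^{-1}=1-S+S^2+O(\sigma^3)$,
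\begin{equation}\label{3.2}
\Xi:=\Gamma-P-Q=(PQP-PQ)+(QPQ-QP)+\sum_{\alpha,\beta}O(\sigma^3)\,|\xi_\alpha\rangle\langle\xi_\beta|.
\end{equation}
Put $T_A=-\Phi_A-K_P$, $T_B=-\Phi_B-K_Q$ and $F=-\Delta+T_A+T_B$. As $\cE$ is quadratic,
\begin{equation}\label{3.3}
\cE(\Gamma)=E_A+E_B+\mathcal C-\cK(P,Q)+\Tr F\Xi+\frac12D(\rho_\Xi,\rho_\Xi)-\frac12\cK(\Xi,\Xi).
\end{equation}
We have $\cK(\Xi,\Xi)\ge0$. Also $|\rho_\Xi|\le C\sigma|u||v|+C\sigma^2(|u|^2+|v|^2)$, so $D(\rho_\Xi,\rho_\Xi)\le C\sigma^2e^{-cR}$ by \eqref{3.1}. The matrix elements $\langle\xi_\alpha,F\xi_\beta\rangle$ are bounded, so the last sum in \eqref{3.2} contributes $O(\sigma^3)$ to $\Tr F\Xi$.

By \eqref{1.4}, $(1-P)(-\Delta+T_A)P=0$. Hence
\begin{equation}\label{3.4}
\Tr F(PQP-PQ)=-\Tr(1-P)FPQ=-\sum_{i,j}\langle u_i,v_j\rangle\,\langle v_j,(1-P)T_Bu_i\rangle.
\end{equation}
We have $\rho_Q*|\cdot|^{-1}\le C(1+|x-R\be|)^{-1}$ everywhere. The nuclear potential of $B$ obeys the same bound outside $B(R\be,2r_*)$, and it is square integrable on this ball. Since $v$ is bounded, we obtain
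\[
|\langle v_j,T_Bu_i\rangle|\le\int|\Phi_B||u||v|\,dx+C\int\big(\rho_Q*|\cdot|^{-1}\big)|u||v|\,dx\le C\tau.
\]
Similarly, by \eqref{1.5} and \eqref{3.1},
\[
|\langle u_k,T_Bu_i\rangle|\le\int|\Phi_B||u|^2dx+CD(|u||v|,|u||v|)\le C/R,
\]
so that $|\langle v_j,PT_Bu_i\rangle|\le C\sigma/R$. Thus \eqref{3.4} is $O(\sigma\tau+\sigma^2/R)$. The term $QPQ-QP$ is estimated in the same way, and \eqref{3.3} gives the result.\qed

\medskip
We next bound the average of the possibly repulsive terms.

\begin{lem}\label{L3b}
For large $R$, we have $\Ex\big[\mathcal C+\sigma\tau+\sigma^2/R\big]\le C\Sigma_R^2/R$, and $\Ex\,\mathcal C\le C\Sigma_R^2/R^2$.
\end{lem}

\noindent\textbf{Proof.} Write $r=|x|$ and $t=|x-R\be|$. Proposition \ref{P2} and independence give
\[
\Ex|u(x)|^2\le Cg(r)^2,\qquad\Ex|v(x)|^2\le Cg(t)^2,\qquad\big\||u(x)||v(x)|\big\|_\Ex\le Cg(r)g(t).
\]
In the variables $(r,t)$, the volume element is $2\pi R^{-1}rt\,drdt$, on a subset of $\{r+t\ge R\}$. For $k=0,1$, we put $s=r+t$ and find
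\begin{align*}
\int\frac{g(r)g(t)}{(1+r)^k}\,dx&\le\frac CR\int_R^\infty(1+s)^be^{-\kappa s}\int_0^s(1+r)^{b-k}\,dr\,ds\\
&\le CR^{2b-k}e^{-\kappa R}.
\end{align*}
For $k=1$ we used that $b>0$. Note also that $g(R)\le C\Sigma_R/R$. By Minkowski's inequality,
\[
\|\sigma\|_\Ex\le C\Sigma_R,\qquad\|\tau\|_\Ex\le C\Sigma_R/R.
\]

It remains to bound $\Ex\,\mathcal C$. With bars denoting spherical averages about the respective centers, independence gives $\Ex\,\mathcal C=\int\bar\Phi_A\,d(\bar\mu_B-\bar\rho_Q)$. By Newton's theorem and neutrality, for $|x|>r_*$,
\[
0\le\bar\Phi_A(x)=\int_{|y|>|x|}\bar\rho_P(y)\Big(\frac1{|x|}-\frac1{|y|}\Big)dy\le Cg(|x|)^2.
\]
On $B(0,r_*)$, the function $\bar\Phi_A$ is integrable and $\bar\rho_Q\le Cg(R)^2$. Therefore $\Ex\,\mathcal C\le Cg(R)^2\le C\Sigma_R^2/R^2$.\qed

\medskip
The exchange term is larger by a logarithm.

\begin{lem}\label{L3c}
For large $R$, we have $\Ex\,\cK(P,Q)\ge c\Sigma_R^2\log R/R$.
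\end{lem}

\noindent\textbf{Proof.} Fix $i,j$ with $f_i\ne0$ and $\tilde f_j\ne0$, and put $m=u_i^*v_j$. Since $\cK(P,Q)=\sum_{k,l}D(u_k^*v_l,u_k^*v_l)$ is a sum of nonnegative terms, duality between $\dot H^1$ and $\dot H^{-1}$ gives
\begin{equation}\label{3.5}
\cK(P,Q)\ge D(m,m)\ge4\pi\,\frac{\big|\int\varphi m\,dx\big|^2}{\int|\nabla\varphi|^2dx}
\end{equation}
for every nonzero Lipschitz function $\varphi$ with compact support. Write $x=(x_1,x')$ and choose $\varphi(x)=\chi(x_1/R)\psi(|x'|)$. Here $\chi\in C_c^\infty((\frac14,\frac34);[0,1])$ equals $1$ on $[\frac13,\frac23]$, and
\[
\psi(s)=\min\Big\{1,\ \frac{6\log_+(R^{2/3}/s)}{\log R}\Big\}.
\]
Thus $\psi=1$ on $[0,R^{1/2}]$ and $\psi=0$ on $[R^{2/3},\infty)$, and
\begin{equation}\label{3.6}
\int|\nabla\varphi|^2dx\le\frac{CR}{\log R}+CR^{1/3}\le\frac{CR}{\log R}.
\end{equation}
The tube $\{R/3\le x_1\le2R/3,\ |x'|\le\sqrt R\}$ has volume $\pi R^2/3$, and on it $|x|+|x-R\be|\le R+3$. Hence
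\begin{equation}\label{3.7}
\Omega_R:=\int\varphi(x)g(|x|)g(|x-R\be|)\,dx\ge c\Sigma_R.
\end{equation}

On the support of $\varphi$ we have $|x|\ge R/4$ and $x/|x|=\be+O(R^{-1/3})$. The point $O^{-1}x/|x|$ is uniformly distributed on $S^2$. By Proposition \ref{P2} and the continuity of translations in $L^2(SO(3))$,
\[
\big\|g(|x|)^{-1}u_i(x)-f_i(O^{-1}\be)\big\|_\Ex\to0\quad\text{as }R\to\infty,
\]
uniformly on the support of $\varphi$. In the same sense, $g(|x-R\be|)^{-1}v_j(x)$ converges to $U\tilde f_j(-O'^{-1}\be)$. Put $\zeta:=f_i(O^{-1}\be)^*U\tilde f_j(-O'^{-1}\be)$. Since $u$ and $v$ are independent, we may multiply these two limits, and Minkowski's inequality gives
\[
\Big\|\int\varphi m\,dx-\Omega_R\zeta\Big\|_\Ex=o(\Omega_R).
\]
Finally, $\Ex|\zeta|^2=q^{-1}\|f_i\|^2_{L^2(S^2)}\|\tilde f_j\|^2_{L^2(S^2)}>0$. The lemma now follows from \eqref{3.5}--\eqref{3.7}.\qed

\medskip
\noindent\textbf{Proof of Proposition \ref{P3}.} Lemmas \ref{L3a}--\ref{L3c} give
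\[
\Ex\,\cE(\Gamma)\le E_A+E_B-(c\log R-C)\Sigma_R^2/R,
\]
and $\Sigma_R^2/R=R^{2/\kappa-1}e^{-2\kappa R}$. For some choice of $(O,O',U)$, the energy $\cE(\Gamma)$ does not exceed its mean.\qed

\section{Dissociation of Minimizing Sequences}

We start from some elementary properties of \eqref{1.1}. Moving compactly supported trial states far apart shows that $E(N;z,X)$ is nonincreasing in $N$, and that
\begin{equation}\label{4.1}
E(N+N';z\cup z')\le E(N;z)+E(N';z').
\end{equation}
For $\gamma\ge0$, the kernel $\rho_\gamma(x)\rho_\gamma(y)-\operatorname{tr}\gamma(x,y)\gamma(y,x)$ is nonnegative. So Hardy's inequality bounds the kinetic energy and the nuclear repulsion of almost minimizers, and it shows that $E(N;z,X)$ is continuous in $X$.

Let $\sum_j\chi_j^2=1$ be a smooth partition of unity and $\gamma_j=\chi_j\gamma\chi_j$. The IMS formula and the same nonnegativity give
\begin{equation}\label{4.2}
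\sum_j\mathcal T(\gamma_j)\le\mathcal T(\gamma)+\sum_j\int|\nabla\chi_j|^2\rho_\gamma\,dx,
\end{equation}
where $\mathcal T(\gamma):=\Tr(-\Delta\gamma)+\frac12D(\rho_\gamma,\rho_\gamma)-\frac12\cK(\gamma,\gamma)\ge0$.

We call $\gamma$ \emph{admissible} if $0\le\gamma\le1$ and $\gamma$ has finite rank with range in $H^1$. By Lemma \ref{A2} and monotonicity in $N$,
\begin{equation}\label{4.3}
\cE_X(\gamma)\ge E(N;z,X)\quad\text{if $\gamma$ is admissible and }\Tr\gamma\le N.
\end{equation}

\begin{lem}\label{L4a}
Suppose that $N=0$ or $E(N;z,X)<E(N-1;z,X)$. For every large $r$ there is an admissible $\gamma$, with density supported in $B(0,r)$, such that
\[
N-Cr^{-2}\le\Tr\gamma\le N,\qquad\cE_X(\gamma)\le E(N;z,X)+Cr^{-2}.
\]
\end{lem}

\noindent\textbf{Proof.} Let $N\ge1$ and write $E(N)=E(N;z,X)$. Take a projection $P$ of rank $N$ with $\cE_X(P)\le E(N)+r^{-2}$. Take $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ on $B(0,r/2)$, $\operatorname{supp}\chi_1\subset B(0,r)$ and $|\nabla\chi_j|\le C/r$. Put $\gamma=\chi_1P\chi_1$ and $\theta=N-\Tr\gamma$. By \eqref{4.2},
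\[
\cE_X(\gamma)\le E(N)+Cr^{-2}+C\theta/r.
\]
By Lemma \ref{A2}(i), $\cE_X(\gamma)\ge E(N)+\big(E(N-1)-E(N)\big)\min\{\theta,1\}$. As $\theta\le N$, these bounds give $\theta\le Cr^{-2}$ for large $r$.\qed

\medskip
The next lemma is the HF version of the compactness criterion of \cite{CL}.

\begin{lem}\label{L4b}
If $z$ is not stable, then it has a partition into stable lists $z^1,\dots,z^J$ with $J\ge2$ and $I(z)=\sum_jI(z^j)$.
\end{lem}

\noindent\textbf{Proof.} Let $X^n$ be a minimizing sequence. The distances between the nuclei are bounded below. Along a subsequence, the nuclei form clusters $z^1,\dots,z^J$ with centers $c_j^n$ whose mutual distances diverge, and the positions relative to $c_j^n$ converge to configurations $Y^j$. Since $z$ is not stable and the energy is continuous in $X$, we have $J\ge2$.

Put $L=\min_{j\ne k}|c_j^n-c_k^n|$. Choose a partition $\sum_{j=1}^J\chi_j^2=1$ with $\chi_j=1$ on $B(c_j^n,L/4)$ and $|\nabla\chi_j|\le C/L$. On the support of $\chi_j$, the potential of the other clusters is $O(1/L)$. We apply \eqref{4.2} to a ground state of $(z,X^n)$, discard the repulsion between different clusters, and use Lemma \ref{A2}(ii). Along a further subsequence we find integers $N_j\ge0$ with sum $|z|$ such that
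\[
I(z)\ge\sum_jE(N_j;z^j,Y^j).
\]
By \eqref{4.1}, equality holds, and $E(N_j;z^j,Y^j)=E(N_j;z^j)$ for each $j$. Also by \eqref{4.1}, no other distribution of the electrons gives a smaller sum. It remains to prove that $N_j=|z^j|$.

Otherwise we may assume that $N_1<|z^1|$ and $N_2>|z^2|$. By \eqref{1.3}, adding an electron to the first cluster strictly lowers its energy. The optimality of the distribution then forces
\[
E(N_2;z^2,Y^2)<E(N_2-1;z^2,Y^2).
\]
So Lemma \ref{L4a} applies to both clusters and gives states $\gamma_1,\gamma_2$. Their net charges are at least $1$ and at most $-\frac12$, respectively. Place them at distance $\Lambda r$, with $\Lambda\ge4$. The supports are disjoint, so the sum of the two states is admissible and there is no exchange between them. Their electrostatic interaction is at most
\[
-\frac1{2\Lambda r}+\frac C{\Lambda^2r}.
\]
We fix $\Lambda$ large and then let $r$ be large. By \eqref{4.3},
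\[
E(N_1+N_2;z^1\cup z^2)<E(N_1;z^1)+E(N_2;z^2).
\]
Together with \eqref{4.1}, this yields $I(z)<I(z)$, a contradiction.\qed

\medskip
For Proposition \ref{prop} we also need the familiar attraction between a multipole and an induced dipole.

\begin{lem}\label{L4c}
Suppose that $(z^A,X^A)$ has a ground state which is not multipole-free. Then for every $(z^B,X^B)$, with ground state energies $E_A$ and $E_B$, we have $I(z^A\cup z^B)<E_A+E_B$.
\end{lem}

\noindent\textbf{Proof.} Let $\ell\ge1$ be the lowest degree of a nonzero multipole moment. Cut off both ground states at radius $R/4$ as in Lemma \ref{L4a}. By \eqref{1.5} and \eqref{4.2}, the traces change by $O(e^{-cR})$, and the energies increase by at most $Ce^{-cR}$. The potential $\Phi_R$ of the truncated fragment $A$ is harmonic outside $B(0,R/4)$. The multipole expansion gives
\[
\Phi_R(x)=h(x)|x|^{-2\ell-1}+O(R^{-\ell-2})\quad\text{for }|x|\ge R/2,
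\]
where $h\ne0$ is a homogeneous harmonic polynomial of degree $\ell$. Choose a unit vector $\omega$ with $h(\omega)\ne0$. By interior estimates for harmonic functions, $\beta:=\omega\cdot\nabla\Phi_R(R\omega)$ satisfies $cR^{-\ell-2}\le|\beta|\le CR^{-\ell-2}$, and $D^2\Phi_R$ is bounded on $B(R\omega,1)$.

Rotate the truncated fragment $B$ at random. Translate its nuclei by $R\omega$ and its electrons by $(R+t)\omega$, where $|t|\le1$. The shift only affects the attraction between these nuclei and these electrons. On average, it replaces the electronic potential at each nucleus by its mean over a sphere of radius $|t|$. The Laplacian of this potential is bounded, so the cost is at most $Ct^2$. By the mean value property, the average interaction with $A$ is
\[
|z^B|\big(\Phi_R(R\omega)-\Phi_R((R+t)\omega)\big)+O(e^{-cR})\le-|z^B|\beta t+Ct^2+Ce^{-cR}.
\]
The supports of the two states are disjoint. Taking for $t$ a small multiple of $\beta$, we obtain from \eqref{4.3}
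\[
I(z^A\cup z^B)\le E_A+E_B-cR^{-2\ell-4}+Ce^{-cR}<E_A+E_B
\]
for large $R$.\qed

\subsection{Proofs of Theorem \ref{thm} and Proposition \ref{prop}}

\noindent\textbf{Proof of Theorem \ref{thm}.} Apply Proposition \ref{P3} to two copies of one ground state of the atom, with its nucleus at the origin. Rotations do not move this nucleus, so we obtain \eqref{1.6}. In particular $I(Z,Z)<2I(Z)$. If $(Z,Z)$ were not stable, Lemma \ref{L4b} would give $I(Z,Z)=2I(Z)$. Hence it is stable.\qed

\medskip
\noindent\textbf{Proof of Proposition \ref{prop}.} By Lemma \ref{L4b}, we can always write $I(z)=\sum_{j=1}^JI(z^j)$ with stable $z^j$, where $J\ge2$ if $z$ is not stable.

(i) Proposition \ref{P3}, applied to two copies of a ground state of $z^1$ at an optimal geometry, gives $I(z^1\cup z^1)<2I(z^1)$. Then \eqref{4.1} gives $I(z\cup z)<2I(z)$.

(ii) By \eqref{4.1}, we must have $I(z^j\cup z^k)=I(z^j)+I(z^k)$ for all $j\neq k$. Lemma \ref{L4c} shows that all the ground states are multipole-free. Proposition \ref{P3} shows that their decay rates are distinct. If two fragments consisted of the same nuclei, we could choose the same geometry and ground state for both, and their rates would agree.

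(iii) Let $\mathcal S\subset\{1,\dots,n\}$ be the set of sizes of stable clusters. By (ii), each of the integers $0,1,\dots,n$ is the sum of a subset of $\mathcal S$. Hence $2^{\#\mathcal S}\ge n+1$.\qed

\appendix
\section{Appendix}

We prove here Lemma \ref{A1}, used in Section 2, and Lemma \ref{A2}, used in Section 4.

\begin{lem}\label{A1}
Let $\kappa>0$. There is $r_0$, independent of $\ell$, such that for each integer $\ell\ge0$ the equation
\begin{equation}\label{A.1}
a_\ell'=a_\ell^2-\Big(\kappa^2-\frac1r+\frac{\ell(\ell+1)}{r^2}\Big)
\end{equation}
has a solution $a_\ell\ge\kappa/2$ on $[r_0,\infty)$ with the following properties. First,
\begin{equation}\label{A.2}
a_0=\kappa-\frac1{2\kappa r}+O(r^{-2}),\qquad a_0'=O(r^{-2}).
\end{equation}
Second, $w_\ell:=a_\ell-a_0$ satisfies $0\le w_\ell\le\ell(\ell+1)/(\kappa r^2)$, and
\begin{equation}\label{A.3}
w_\ell'\le-\frac{w_\ell}r\quad\text{everywhere},\qquad w_\ell'\le-\frac{3w_\ell}{2r}\quad\text{where }w_\ell\le\frac\kappa4.
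\end{equation}
\end{lem}

\noindent\textbf{Proof.} Take $r_0$ so large that the bracket in \eqref{A.1} exceeds $\kappa^2/4$. The Whittaker function $W(r)=W_{1/(2\kappa),\,\ell+1/2}(2\kappa r)$ is the decaying solution of the associated linear equation, so it has no zeros on $[r_0,\infty)$. Put $a_\ell=-W'/W$. The expansion $W\sim Cr^{1/(2\kappa)}e^{-\kappa r}(1+c_1r^{-1}+\cdots)$ can be differentiated \cite[Chapter 7]{Olver}. This gives \eqref{A.2} and $a_\ell\to\kappa$. By \eqref{A.1}, $a_\ell$ cannot cross the value $\kappa/2$ upwards, so $a_\ell\ge\kappa/2$.

Let $\ell\ge1$, $\lambda=\ell(\ell+1)$ and $w=w_\ell$. Then $w'=(a_\ell+a_0)w-\lambda r^{-2}$ and $w\to0$, so
\[
0<w(r)=\lambda\int_r^\infty s^{-2}\exp\Big(-\int_r^s(a_\ell+a_0)\Big)ds\le\frac\lambda{\kappa r^2}.
\]
For $\theta\in\{1,\frac32\}$, put
\[
\Theta:=w'+\frac\theta rw=\Big(2a_0+w+\frac\theta r\Big)w-\frac\lambda{r^2}.
\]
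At a zero of $\Theta$, differentiating the last expression gives
\begin{equation}\label{A.4}
\Theta'=\frac wr\Big[2(2-\theta)a_0-2(\theta-1)w+2ra_0'+\frac{\theta(1-\theta)}r\Big].
\end{equation}
For $\theta=1$ the bracket is positive if $r_0$ is large, independently of $\ell$. So if $\Theta(r_1)>0$, then $\Theta>0$ on $[r_1,\infty)$, and $r^\theta w$ increases there. This contradicts $0<w=O(r^{-2})$, and proves the first inequality in \eqref{A.3}.

In particular $w$ decreases. If $w(r_1)\le\kappa/4$, then for $\theta=\frac32$ the bracket in \eqref{A.4} is at least $\kappa/4-C/r>0$ on $[r_1,\infty)$. The same argument gives $\Theta(r_1)\le0$.\qed

\medskip
The second lemma is a form of Lieb's variational principle \cite{Lieb}, proved by Bach's argument \cite{Bach}.

\begin{lem}\label{A2}
(i) If $\gamma$ is admissible and $\Tr\gamma=n+t$, with $n$ an integer and $0\le t<1$, then
\[
\cE_X(\gamma)\ge(1-t)E(n;z,X)+tE(n+1;z,X).
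\]
(ii) Let $(z^j,Y^j)$ be finitely many configurations, and let $\gamma_j$ be admissible, with $N=\sum_j\Tr\gamma_j$ an integer. Then there are integers $N_j\ge0$ with sum $N$ such that
\[
\sum_j\cE_{Y^j}(\gamma_j)\ge\sum_jE(N_j;z^j,Y^j).
\]
\end{lem}

\noindent\textbf{Proof.} Diagonalize the operators and list all their nonzero eigenvalues $n_k\in(0,1]$. For fixed eigenfunctions, the direct and exchange self-interactions cancel, so the total energy has the form
\[
c_0+\sum_kc_kn_k+\sum_{k<l}W_{kl}n_kn_l,\qquad W_{kl}\ge0.
\]
Here $W_{kl}=0$ for eigenfunctions of different operators. This function is concave along each line $(n_k+s,n_l-s)$. If $n_k,n_l\in(0,1)$, we can therefore move one of them to $0$ or $1$ without changing the sum of the eigenvalues or increasing the energy. After finitely many such moves, at most one $n_k$ lies in $(0,1)$. In case (ii) none does. In case (i) it equals $t$, and the energy is affine in this variable.\qed

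\begin{thebibliography}{99}

\bibitem{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967), 207--229.

\bibitem{Bach} V. Bach, \emph{Error bound for the Hartree--Fock energy of atoms and molecules}, Comm. Math. Phys. \textbf{147} (1992), 527--548.

\bibitem{CL} I. Catto and P.-L. Lions, \emph{Binding of atoms and stability of molecules in Hartree and Thomas--Fermi type theories, Parts 1--4}, Comm. Partial Differential Equations \textbf{17} (1992) and \textbf{18} (1993).

\bibitem{CGLW} B. Chen, Y. Guo, Y. Luo and J. Wei, \emph{Ground states of one-dimensional fermionic Schr\"odinger systems near a critical exponent}, arXiv:2604.17363.

\bibitem{FS} C. Foias and J.-C. Saut, \emph{Asymptotic behavior, as $t\to+\infty$, of solutions of Navier--Stokes equations and nonlinear spectral manifolds}, Indiana Univ. Math. J. \textbf{33} (1984), 459--477.

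\bibitem{FGL} R. L. Frank, D. Gontier and M. Lewin, \emph{The nonlinear Schr\"odinger equation for orthonormal functions II: application to Lieb--Thirring inequalities}, Comm. Math. Phys. \textbf{384} (2021), 1783--1828.

\bibitem{GLN} D. Gontier, M. Lewin and F. Q. Nazar, \emph{The nonlinear Schr\"odinger equation for orthonormal functions: existence of ground states}, Arch. Ration. Mech. Anal. \textbf{240} (2021), 1203--1254.

\bibitem{HMS} N. C. Handy, M. T. Marron and H. J. Silverstone, \emph{Long-range behavior of Hartree--Fock orbitals}, Phys. Rev. \textbf{180} (1969), 45--48.

\bibitem{Her} C. Herring, \emph{Critique of the Heitler--London method of calculating spin couplings at large distances}, Rev. Mod. Phys. \textbf{34} (1962), 631--645.

\bibitem{Hor} L. H\"ormander, The Analysis of Linear Partial Differential Operators III, Springer, 1985.

\bibitem{LBL} C. Le Bris and P.-L. Lions, \emph{From atoms to crystals: a mathematical journey}, Bull. Amer. Math. Soc. \textbf{42} (2005), 291--363.

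\bibitem{Lieb} E. H. Lieb, \emph{Variational principle for many-fermion systems}, Phys. Rev. Lett. \textbf{46} (1981), 457--459.

\bibitem{LS} E. H. Lieb and B. Simon, \emph{The Hartree--Fock theory for Coulomb systems}, Comm. Math. Phys. \textbf{53} (1977), 185--194.

\bibitem{LT} E. H. Lieb and W. E. Thirring, \emph{Universal nature of van der Waals forces for Coulomb systems}, Phys. Rev. A \textbf{34} (1986), 40--46.

\bibitem{Lions} P.-L. Lions, \emph{Solutions of Hartree--Fock equations for Coulomb systems}, Comm. Math. Phys. \textbf{109} (1987), 33--97.

\bibitem{Olver} F. W. J. Olver, Asymptotics and Special Functions, Academic Press, 1974.

\bibitem{Sug} Y. Sugiura, \emph{\"Uber die Eigenschaften des Wasserstoffmolek\"uls im Grundzustande}, Z. Phys. \textbf{45} (1927), 484--492.

\bibitem{Teller} E. Teller, \emph{On the stability of molecules in the Thomas--Fermi theory}, Rev. Mod. Phys. \textbf{34} (1962), 627--631.

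\end{thebibliography}
\end{document}
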